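\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[title]{appendix}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
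\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Roughness of the Elastic Interface\\ Exceeds the Flory Value}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The elastic manifold is a $d$-dimensional surface with $N$ transverse components in a random potential. The replica theory of M\'ezard and Parisi, which is designed for $N\to\infty$, assigns it the Flory roughness exponent, equal to $(4-d)/(4+N)$ for short-range disorder. Fisher's functional renormalization group predicts that at finite $N$ the true exponent is strictly larger.

We prove this prediction for interfaces ($N=1$) in dimensions $d=2$ and $d=3$. In a box of side $L$ the typical displacement is at least of order $L^{(4-d)/5+\delta}$, where $\delta>0$ depends only on $d$. This holds at every temperature, including zero, and at every strength of the disorder. It also holds for a range of non-integrable power-law correlations, where it shows that the M\'ezard--Parisi formula fails at $N=1$. Along the way we obtain the scaling relation between displacement and free energy up to constant factors.

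The proof plants rare favorable patches in the environment. A patch attracts the interface from much further away than its own width, and superposing patches of many sizes turns this into an improvement of the exponent.
\end{abstract}

\tableofcontents

\section{Introduction}

An elastic surface in a random potential pays elastic energy to reach favorable parts of its environment. The main quantity describing the outcome is the roughness exponent: over a distance $L$, the surface is expected to move by a power of $L$. For the elastic manifold, with internal dimension $d<4$ and $N$ transverse components, there are two classical theories of this power.

The first is the replica theory of M\'ezard and Parisi \cite{MP}. When the correlations of the potential decay like $|u|^{-\gamma}$, it gives the exponent $(4-d)/(4+\gamma)$ in its long-range regime. At finite $N$ the same variational method treats all integrable correlations as if $\gamma=N$, and gives $(4-d)/(4+N)$. These are the \emph{Flory values}, which also follow from balancing the elastic energy against the bare disorder. Ben Arous and Kivimae have made the limit $N\to\infty$ of this theory rigorous. They computed the free energy \cite{BK1}, analyzed the breaking of replica symmetry \cite{BK2}, and derived the exponents of the polymer \cite{BK3}.

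The second is the functional renormalization group of Fisher \cite{Fisher}. Here the disorder seen at large scales is not the bare one, because the optimization at each scale produces more of it. The short-range exponent should then exceed the Flory value. For $N=1$ the prediction is $0.2083\,(4-d)$ to first order in $4-d$, against $0.2\,(4-d)$. Simulations give $0.41\pm0.01$ for $d=2$ and $0.22\pm0.01$ for $d=3$ \cite{Middleton}, against $0.4$ and $0.2$. On the rigorous side, Dembin, Elboim, Hadas and Peled \cite{DEHP} proved that the Flory value is a lower bound for the ground state, which leaves both theories standing.

In this paper we show that the Flory value is not the exponent of the interface in dimensions two and three. The case $d=2$, $N=1$ is the standard model of a domain wall in a three-dimensional magnet with random bonds.

\subsection{Results on the Roughness}

Fix $d\in\{2,3\}$. By a \emph{scale} we mean a power of two that is at least $4$. For a scale $L$ let $\Om_L=\{0,\dots,L\}^d$ and $\Om_L^\circ=\{1,\dots,L-1\}^d$. A configuration is a function $u:\Om_L\to\R$ vanishing off $\Om_L^\circ$, and its energy is
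\begin{equation}
\cH(u)=\frac12\sum_{x\sim y}(u_x-u_y)^2-\sum_{x\in\Om_L^\circ}V_x(u_x),
\end{equation}
where the first sum is over edges. For $\beta\in(0,\infty)$ we set $F_L=\beta^{-1}\log\int e^{-\beta\cH(u)}du$ and write $\langle\cdot\rangle$ for the Gibbs average. For $\beta=\infty$ we set $F_L=-\min\cH$, and $\langle\cdot\rangle$ is evaluation at the minimizer. This is the model of \cite{BK1} at $N=1$, with a zero boundary condition in place of the mass.

To define the potential, let $(\cZ,\nu)$ be a standard $\sigma$-finite measure space, and let $(W_x)_{x\in\Z^d}$ be independent white noises on $\R\times\cZ$. Fix a nonzero square integrable kernel $b\ge0$ on $\R\times\cZ$, and put
\begin{equation}
V_x(u)=\int b(u-y,z)\,W_x(dy,dz).
\end{equation}
We assume that the covariance $R(u)=\E[V_x(u)V_x(0)]$ is H\"older continuous. The range of the disorder is measured by
\[
\omega(h)^2=\int_{|y|\ge h}\int_{\cZ}b(y,z)^2\,\nu(dz)\,dy .
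\]
Given a number $\eps_0>0$, we call the disorder \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(SR)] $h\,\omega(h)^2\to0$ as $h\to\infty$;
\item[(LR)] $\int_0^\infty R=\infty$ and $\limsup_{h\to\infty}h\,\omega(h)^2\big/\int_0^hR\le\eps_0$.
\end{itemize}

The smoothed white noise of \cite{DEHP} has a compactly supported kernel, so it satisfies (SR). The covariances of \cite{BK1} are $R(u)=\int_0^\infty e^{-z^2u^2}\nu(dz)$, up to an additive constant that does not affect the Gibbs measure. They come from the kernel $b(y,z)=(4z^2/\pi)^{1/4}e^{-2z^2y^2}$, for which $\omega(h)^2\le R(h)$. Since such an $R$ decreases on $[0,\infty)$, it satisfies (SR) whenever it is integrable.

We write
\[
\zeta=\frac{4-d}{5},\qquad \xi(L)=\E\Big\langle\frac1{|\Om_L^\circ|}\sum_{x}|u_x|\Big\rangle
\]
for the Flory value and the mean displacement. Our main result is the following.

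\begin{theorem}\label{thm:main}
There are $\delta,\eps_0>0$, depending only on $d\in\{2,3\}$, with the following property. For every admissible disorder and every $\beta\in(0,\infty]$ there is $c>0$ such that, for all large scales $L$,
\[
\xi(L)\ge cL^{\frac{4-d}5+\delta},\qquad \Var(F_L)^{1/2}\ge cL^{\frac{3d-2}5+2\delta}.
\]
\end{theorem}

Because some non-integrable correlations are admissible, the power-law formula of M\'ezard and Parisi breaks down before the short-range regime is reached. This was predicted in \cite{HH,BF}.

\begin{corr}\label{cor:power}
There is $\gamma_0=\gamma_0(d)<1$ such that if $R(u)=g(1+u^2)^{-\gamma/2}$ with $g>0$ and $\gamma>\gamma_0$, then at every temperature
\[
\liminf_{L\to\infty}\frac{\log\xi(L)}{\log L}>\frac{4-d}{4+\min(\gamma,1)}.
\]
\end{corr}
\begin{proof}
This $R$ is a mixture of Gaussians, so $\omega^2\le R$. For $\gamma>1$ we have (SR). For $\gamma\le1$ we have $hR(h)/\int_0^hR\to1-\gamma$, so (LR) holds if $\gamma\ge1-\eps_0$. Take $\gamma_0\in[1-\eps_0,1)$ with $(4-d)/(4+\gamma_0)<\zeta+\delta$.
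\end{proof}

Theorem \ref{thm:main} is a consequence of a more precise statement. For $\eta\in(0,1/4]$ let $J_\eta=[\eta L,(1-\eta)L]^d\cap\Z^d$ be the \emph{core} of the box, and define the part of the variance that is due to the core by
\[
\sigma_\eta(L)^2=\E\Var\big(F_L\,\big|\,W_x,\ x\notin J_\eta\big).
\]
We use $\P$ for the joint law of the disorder and of a sample $u$ from the Gibbs measure.

\begin{theorem}\label{thm:precise}
There are positive constants $\delta,\eps_0,\eta_*,c,C$, depending only on $d$, such that for every admissible disorder and every $\beta\in(0,\infty]$ there is $L_0$ for which the following hold at all scales $L\ge s\ge L_0$:
\begin{enumerate}
\item $\xi(L)\ge c\,(L/s)^{\zeta+\delta}\,\xi(s)$;
\item $\P(\|u\|_\infty>t\,\xi(L))\le Ct^{-200}$ for all $t>0$;
\item $c\,\xi(L)^2L^{d-2}\le\sigma_{\eta_*}(L)\le C\,\xi(L)^2L^{d-2}$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} follows from the first and third items, as $\Var F_L\ge\sigma_{\eta_*}(L)^2$. The third item is the scaling relation between energy and displacement, with no correction factor and no assumption that exponents exist.

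\begin{remark}
We do not determine the exponent, nor show that it exists. Our $\delta$ is very small and is not computed. The restriction to $N=1$ is essential to the proof, which uses the ordering of configurations in two places.
\end{remark}

\subsection{Outline of the Proof}

Suppose that over a long range of scales $s$ the interface has the Flory size $r_s\approx s^\zeta$, so that the energy scale is $E_s=r_s^2s^{d-2}$. Most of the work goes into showing that this is impossible, with constants that depend only on $d$. It follows that the ratio of the true size to the Flory size doubles whenever the scale is multiplied by a fixed factor. Section \ref{section:main} makes this deduction from three propositions, which the remaining sections prove.

To reach the contradiction, take a cube of side $s$ and a window of heights of width about $r_s$. At an entropy cost of order $K^2$, we can condition the disorder there to be better than usual by $KE_s$. An interface passing within distance $\sqrt K\,r_s$ of this patch profits from bending to use it. The gain, integrated over the height of the patch, is therefore of order $K^{3/2}$, whereas the square root of the entropy is only of order $K$. This is carried out in Section \ref{section:planting}. The difficulty is that for $d\ge2$ two surfaces cannot be concatenated. We instead force them to cross, and exchange their minimum and maximum.

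A single size of patch does not give a contradiction, because a lower bound on a variance is governed by the $L^2$ norm of the density of the patch, which is exponentially large in $K^2$. In Section \ref{section:multiscale} we superpose patches of exponentially many sizes. Seen from one patch, the smaller ones add up to a nearly Gaussian variable, and this replaces the $L^2$ norm by the square root of the entropy. The free energy at the top scale $L$ then fluctuates by much more than $E_L$, which contradicts the upper bound of Section \ref{section:shear}.

The argument needs to know that the interface oscillates by $O(r_s)$ on most cubes of side $s$, with no loss as $L/s$ grows. It also needs the environment near the interface to be not too atypical. Both are proved in Section \ref{section:regularity}. Appendix \ref{section:appendix} collects the classical inequalities that we use.

\subsection{Related Works}

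The closest work is \cite{DEHP}. For the ground state in finite-range disorder, it places the exponent between $(4-d)/(4+N)$ and $(4-d)/4$, and it proves versions of the scaling relation. We know of no published improvement of its lower bound for $d=2,3$. We borrow its systematic use of the invariance of the disorder under shears. Part (a) of our Lemma \ref{lem:variance} adapts one half of its scaling relation to positive temperature and unbounded range. For fractional Brownian potentials, whose correlations grow with distance, Dembin, Elboim and Peled \cite{DEP} proved that the Flory value is exact.

For $d=N=1$ the Flory value is $3/5$ and the expected exponent is $2/3$. Lower bounds of Flory type for paths go back to Licea, Newman and Piza \cite{LNP} and to W\"uthrich \cite{Wuthrich}, and Lacoin \cite{Lacoin} treated power-law correlations. Part (c) of Lemma \ref{lem:variance} belongs to this line, which descends from the variance bound of Aizenman and Wehr \cite{AW}. For planar rotationally invariant first passage percolation, Basu, Sidoravicius and Sly \cite{BSS2} improved the \emph{upper} bound on the variance by a power, also by gaining a constant at many scales. Our use of record scales is similar to that in their earlier paper \cite{BSS1}.

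Two further ingredients are adapted from elsewhere. The maximization of a weighted oscillation in Lemma \ref{lem:deterministic} is in the spirit of Simon's proof of the Schauder estimates \cite{Simon}. The counting in Lemma \ref{lem:selection} is an entropy form of the usual bound for greedy lattice animals \cite{CGGK}.

For the physics of the problem beyond \cite{MP,Fisher}, see \cite{BF} for the excess over the Flory value at large $N$, and \cite{CLW} for the second order in $4-d$.

\subsection{Notation}

Distances in $\Z^d$ are taken in $\ell^\infty$. A \emph{cube} of side $s\ge1$ is a set $Q=x_Q+\{0,\dots,s\}^d$. Its interior $Q^\circ$ and its core $J_\eta(Q)$ are defined as for $\Om_L$, and $\partial Q=Q\setminus Q^\circ$. For a scale $s\le L$, let $\cQ_s$ be the set of cubes $Q\subseteq\Om_L$ of side $s$ with $x_Q\in\frac s4\Z^d$. We have $|\cQ_s|\asymp(L/s)^d$, and $\avg$ denotes the average over a finite set. The discrete Laplacian is $\Delta$, and $\osc_Qu=\max_Qu-\min_Qu$. If $g$ is defined on $\partial Q$, then $\hat g$ is its harmonic extension to $Q$.

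The model in a cube $Q$ with given boundary values is defined by the energy $\cH_Q$, which includes the sites of $Q^\circ$ and the edges meeting $Q^\circ$. We write $F_Q$ for its free energy. For a set $\cU$ of configurations, $F(\cU)$ is the free energy with the integral, or the infimum, restricted to $\cU$. A superscript indicates the disorder when needed. We set $\beta^{-1}=0$ when $\beta=\infty$.

The variable $\sup_y|V_x(y)|/\sqrt{\log(2+|y|)}$ has Gaussian tails, so in a fixed cube the free energy and $\|u\|_\infty$ have all moments. Also $R(u)<R(0)$ for $u\neq0$. Hence, for deterministic boundary values, the minimizer is a.s.\ unique \cite[Lemma 2.6]{KP}, and it is not a.s.\ zero.

Constants $c,C$ may change from line to line. They depend only on $d$ and on the parameters shown as subscripts, never on $b$ or $\beta$.

\section{From Active Scales to the Main Theorems}\label{section:main}

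In this section we prove Theorem \ref{thm:precise}, assuming the statements that are proved later. Fix $p=200$. For the model in $\Om_s$ define
\[
\rho(s)=\sup_{h>0}h\,\P(\|u\|_\infty>h)^{1/p}\in(0,\infty),\qquad \Theta(L)=\max_{s\le L}\rho(s)s^{-\zeta},
\]
where the maximum is over scales. A scale $L$ is a \emph{record} if $\rho(L)=\Theta(L)L^\zeta$. Given a \emph{level} $\theta>0$, we write
\begin{equation}\label{eq:flory}
r_s=\theta s^\zeta,\qquad E_s=r_s^2s^{d-2},\qquad\text{so that}\qquad E_s^2\,r_s=\theta^5s^d .
\end{equation}
The last identity is the defining property of the Flory value. If $\theta\ge\Theta(L)$, then $\P(\|u\|_\infty>tr_s)\le t^{-p}$ in $\Om_s$ for all scales $s\le L$.

\begin{defin}
At a given level, a scale $s$ is \emph{$\eta$-active} if $\sigma_\eta(s)\ge\eta E_s$. It is \emph{$\eps$-large} if
\[
\min(s,\beta E_s)\ge\eps^{-1}\qquad\text{and}\qquad s^{d/2}\omega(\eps r_s)\le\eps E_s .
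\]
\end{defin}

Activity persists when $\eta$ is decreased. Largeness says that the lattice, the temperature and the tail of the kernel are all negligible at scale $s$.

Let $F_L'$ be the free energy after the noise over $J_\eta$ is replaced by an independent copy. Then $\E(F_L-F_L')^2=2\sigma_\eta(L)^2$. The following bounds are proved in Section \ref{section:shear}.

\begin{lem}\label{lem:variance}
(a) For all $h,t>0$,
\[
\P\Big(|F_L-F_L'|>C_\eta h^2L^{d-2}+C\beta^{-1}+CtL^{d/2}\omega(h)\Big)\le C\,\P(\|u\|_\infty>h)+Ce^{-t^2/2}.
\]
(b) If $\theta\ge\Theta(L)$, then $\|F_L-F_L'\|_4\le C_\eta E_L+C\beta^{-1}+CL^{d/2}\omega(r_L)$.

\noindent(c) If $\theta\ge\Theta(L)$, then $\sigma_{1/4}(L)^2\ge c\,L^dr_L^{-1}\int_0^{r_L}R=c\,\theta^{-5}E_L^2\int_0^{r_L}R$.
\end{lem}

By (b) and the Paley--Zygmund inequality, if $L$ is $\eta$-active and $1$-large at a level $\theta\ge\Theta(L)$, then
\begin{equation}\label{eq:PZ}
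\P(|F_L-F_L'|\ge\eta E_L)\ge c_\eta .
\end{equation}

We next state the regularity estimate and the three main propositions. Let $\alpha=\zeta-1/20$, and let
\[
\Phi=\max_{Q\subseteq\Om_L}\Big(\frac{L}{\mathrm{side}(Q)}\Big)^{\alpha}\osc_Qu
\]
be the H\"older norm of the interface. Note that $\|u\|_\infty\le\Phi$.

\begin{prop}\label{prop:holder}
If $\theta\ge\Theta(L)$, then $\P(\Phi>tr_L)\le Ct^{-p}$ for all $t>0$.
\end{prop}

\begin{prop}[Records are active]\label{prop:record}
There are $\eta_0,\eps>0$ such that every record $L$ that is $\eps$-large at level $\Theta(L)$ is $\eta_0$-active at that level.
\end{prop}

\begin{prop}[Activity propagates]\label{prop:onestep}
For each $\eta$ there is $\eta'>0$ such that, for each $n$, the following holds with some $\eps>0$. If $2s\le L\le ns$, and $s$ is $\eta$-active and $\eps$-large at a level $\theta\ge\Theta(L)$, then $L$ is $\eta'$-active at level $\theta$.
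\end{prop}

\begin{prop}[Flory scaling cannot last]\label{prop:multiscale}
For each $\eta$ there are a power of two $n$ and $\eps>0$ such that, if all scales in $[s,ns]$ are $\eta$-active and $\eps$-large at level $\theta$, then $\Theta(ns)>\theta$.
\end{prop}

The constants in these propositions do not depend on $b$ or $\beta$. The next lemma is the only place where admissibility is used.

\begin{lem}\label{lem:large}
For each $\eps>0$ there is $\eps_0=\eps_0(\eps,d)>0$ such that the following holds for admissible disorder. All sufficiently large scales $s$ are $\eps$-large at every level $\theta\ge\Theta(s)$, and $\Theta$ is unbounded.
\end{lem}
\begin{proof}
Since $\theta\ge\Theta(4)>0$, both $r_s$ and $\beta E_s$ tend to infinity uniformly in $\theta$.

Assume (SR). By \eqref{eq:flory}, $s^d\omega(\eps r_s)^2=\theta^{-5}E_s^2\,r_s\,\omega(\eps r_s)^2=o(E_s^2)$. So large scales are $\eps$-large, for every $\eps$. Suppose that $\Theta$ is bounded by some $\theta$. By Lemma \ref{lem:variance}(c) there is $\eta>0$ such that all large scales are $\eta$-active at level $\theta$. This contradicts Proposition \ref{prop:multiscale}.

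Assume (LR), and let $\bar R(h)=h^{-1}\int_0^hR$. For large $h$ we have $\omega(h)^2\le2\eps_0\bar R(h)$. Parts (b) and (c) of Lemma \ref{lem:variance} give
\[
c\,s^d\bar R(r_s)\le CE_s^2+C\eps_0\,s^d\bar R(r_s).
\]
For small $\eps_0$ this yields $s^d\bar R(r_s)\le CE_s^2$, that is, $\int_0^{r_s}R\le C\theta^5$. Taking $\theta=\Theta(s)$ shows that $\Theta$ is unbounded. Moreover
\[
s^d\omega(\eps r_s)^2\le2\eps_0\eps^{-1}s^d\bar R(r_s)\le C\eps_0\eps^{-1}E_s^2,
\]
which is at most $\eps^2E_s^2$ if $\eps_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Let $\eta'$ be given by Proposition \ref{prop:onestep} for $\eta=\eta_0/4$, and put $\eta_*=\min(\eta',\eta_0/4)$. Let $n$ be given by Proposition \ref{prop:multiscale} for $\eta_*$. Choose $\eps$ small enough for the three propositions with these parameters and for the last paragraph below. Take $\eps_0$ from Lemma \ref{lem:large}. All of these depend only on $d$.

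Let $s$ be a large record. We claim that $\Theta(ns)>2\Theta(s)$. Otherwise the level $\theta=2\Theta(s)$ is at least $\Theta(ns)$. By Proposition \ref{prop:record}, $s$ is $\eta_0/4$-active at this level. By Proposition \ref{prop:onestep}, all scales in $[s,ns]$ are then $\eta_*$-active. This contradicts Proposition \ref{prop:multiscale}.

Now let $L$ be any large scale and let $s$ be the last record with $s\le L$. Then $\Theta(s)=\Theta(L)$, and $s$ is large because $\Theta$ is unbounded. The claim gives $L<ns$ and
\begin{equation}\label{eq:doubling}
\Theta(nL)\ge\Theta(ns)>2\Theta(L).
\end{equation}
By Propositions \ref{prop:record} and \ref{prop:onestep}, $L$ is $\eta_*$-active at level $\Theta(L)$.

We work at this level and show that $\xi(L)\asymp r_L$. The upper bound follows from the definition of $\rho$. For the lower bound, apply Lemma \ref{lem:variance}(a) with $t$ a large constant and $h$ a small constant times $r_L$. If $\eps$ is small, the threshold there is below $\eta_*E_L$, so \eqref{eq:PZ} gives $\P(\|u\|_\infty>cr_L)\ge c$. By Proposition \ref{prop:holder}, with probability at least $c/2$ we also have $\Phi\le Cr_L$. On this event $|u|\ge cr_L/2$ on a fixed fraction of the box. Thus $\xi(L)\asymp\Theta(L)L^\zeta$. The first item now follows from \eqref{eq:doubling}, with $\delta=\log2/\log n$. The second follows from the definition of $\rho$, and the third from activity and Lemma \ref{lem:variance}(b).
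\end{proof}

\section{Shears, Ordering and the Free Energy}\label{section:shear}

Here we record the two structural properties of the model and prove Lemma \ref{lem:variance}. For a deterministic $\varphi:\Z^d\to\R$, let $W^\varphi$ be the noise translated so that $V^\varphi_x(u)=V_x(u+\varphi_x)$. It has the same law as $W$.

\begin{lem}\label{lem:shear}
(a) The Gibbs measure in a cube with deterministic boundary values $g$ is the translate by $\hat g$ of the Gibbs measure with zero boundary values in the disorder $W^{\hat g}$.

\noindent(b) If $\varphi$ vanishes off $\Om_L^\circ$ and $\langle\one_\cU\rangle^{W^\varphi}\ge q>0$, then
\[
F_L^W(\cU+\varphi)\ge F_L^{W^\varphi}-\beta^{-1}\log\frac1q+\inf_{u\in\cU}(u,\Delta\varphi)-\frac12\|\nabla\varphi\|^2 .
\]
\end{lem}
\begin{proof}
For $u$ with zero boundary values, $\cH^W(u+\varphi)=\cH^{W^\varphi}(u)-(u,\Delta\varphi)+\frac12\|\nabla\varphi\|^2$. This gives (b). If $\varphi=\hat g$ the cross term vanishes, which gives (a).
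\end{proof}

Given $\eta$, fix $\psi\in C_c^\infty((0,1)^d)$ equal to $1$ on $[\eta,1-\eta]^d$. For a cube $Q$ of side $s$ let $\psi_Q(x)=\psi((x-x_Q)/s)$. As $\Delta\psi_Q$ is supported in $Q$ and has sum zero,
\begin{equation}\label{eq:cutoff}
|(u,\Delta\psi_Q)|\le C_\eta s^{d-2}\osc_Qu,\qquad\|\nabla\psi_Q\|^2\le C_\eta s^{d-2}.
\end{equation}

\begin{lem}\label{lem:order}
(a) The Gibbs measure in a cube is stochastically increasing in the boundary values. At $\beta=\infty$, for deterministic $g$, a.s.\ every minimizer with boundary values below (above) $g$ lies below (above) the minimizer with boundary values $g$.

\noindent(b) Let $Q\subseteq\Om_L^\circ$, $J\subseteq Q^\circ$ and $a,a'\in\R$. Let $\cU$ be the set of configurations on $\Om_L$ with $u\le a$ on $\partial Q$ and $u\ge a'$ on $J$. Among configurations on $Q$ with boundary value $a$, let $\cV$ be any measurable set, and let $\cV^+$ consist of those with $v\ge a'$ on $J$. Then
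\[
F_L\ge F_L(\cU)-F_Q(\cV^+)+F_Q(\cV).
\]
\end{lem}
\begin{proof}
Checking one edge or site at a time, we have
\[
\cH_Q(u\wedge v)+\cH_Q(u\vee v)\le\cH_Q(u)+\cH_Q(v)
\]
for all functions $u,v$ on $Q$. For $\beta<\infty$, (a) follows from the four functions theorem (Lemma \ref{lem:classical}). For $\beta=\infty$ it follows from uniqueness.

For (b), take $u\in\cU$ and $v\in\cV$. Then $u\wedge v$ agrees with $u$ on $\partial Q$, so it extends by $u$ to a configuration on $\Om_L$. Also $u\vee v\in\cV^+$. This proves (b) for $\beta=\infty$. For $\beta<\infty$, apply the four functions theorem with $u$ fixed off $Q^\circ$, and then integrate over those values.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:variance}]
(a) Write $J=J_\eta$, $\cU=\{\|u\|_\infty\le h\}$ and $\varphi=5h\psi_{\Om_L}$. Let $f(W)$ be the conditional expectation of $F_L(\cU)$ given the noise off $J\times\{|y|>2h\}\times\cZ$. Call an event \emph{likely} if its complement has probability at most $C\P(\|u\|_\infty>h)+Ce^{-t^2/2}$. By Markov's inequality, $\langle\one_\cU\rangle\ge1/2$ is likely. Together with Lemma \ref{lem:concentration}, this shows that
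\begin{equation}\label{eq:fclose}
|F_L^W-f(W)|\le\beta^{-1}+tL^{d/2}\omega(h)
\end{equation}
is likely. The same holds for $W^\varphi$ and for the resampled noise $W'$. By Lemma \ref{lem:shear}(b), applied with $\varphi$ and with $-\varphi$, it is also likely that
\[
|F_L^W-F_L^{W^\varphi}|\le C_\eta h^2L^{d-2}+\beta^{-1}.
\]
Hence it is likely that $|f(W)-f(W^\varphi)|$ is at most the threshold in the statement.

Now condition on the noise off $J$. Then $f(W)$ depends on the noise at heights in $[-2h,2h]$, and $f(W^\varphi)$ on the noise at heights in $[3h,7h]$. So $f(W)$ and $f(W')$ have the same conditional law, and each is conditionally independent of $f(W^\varphi)$. It follows that $f(W')-f(W^\varphi)$ has the law of $f(W)-f(W^\varphi)$. The triangle inequality and \eqref{eq:fclose} finish the proof.

(b) Use (a) with $h=\sqrt t\,r_L$ for $t\ge1$, noting that $\omega$ is non-increasing.

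(c) If $S$ is a centered function of the noise over $J_{1/4}$, then $S$ is orthogonal to every function of the remaining noise. Therefore
\begin{equation}\label{eq:test}
\E[F_LS]\le\sigma_{1/4}(L)\,\|S\|_2 .
\end{equation}
Take $S=\sum_{x\in J_{1/4}}\int_{-4r}^{4r}V_x(y)\,dy$, with $r=r_L$. Since $R\ge0$ and $\P(\|u\|_\infty\le2r)\ge1/2$, Gaussian integration by parts gives
\[
\E[F_LS]=\sum_{x\in J_{1/4}}\E\Big\langle\int_{-4r}^{4r}R(u_x-y)\,dy\Big\rangle\ge cL^d\int_0^rR .
\]
Splitting each integral into eight pieces of length $r$ shows that $\|S\|_2^2\le CL^dr\int_0^rR$.
\end{proof}

\section{Regularity of the Interface}\label{section:regularity}

In this section we work in $\Om_L$ at a level $\theta\ge\Theta(L)$. We prove Propositions \ref{prop:holder} and \ref{prop:record}, and two estimates needed in Section \ref{section:planting}. The idea is that a large oscillation can always be traced to a cube on which the interface is far from harmonic but is regular enough to be compared with finitely many deterministic boundary conditions.

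\subsection{Defects}

For a cube $Q$, let $\hat u$ be the harmonic extension of $u|_{\partial Q}$ and set $\ex_Qu=\max_Q|u-\hat u|$.

\begin{defin}
A cube $Q$ of side $s$ is an \emph{$(m,h)$-defect} of $u$ if $\osc_Qu\le mh$, if $|u_x-u_y|\le h/2$ for all $x,y\in Q$ with $|x-y|\le s/m$, and if $\ex_Qu>3h$.
\end{defin}

\begin{lem}\label{lem:defect}
Let $Q\in\cQ_s$, $m\ge1$ an integer, $h>0$ and $j\in\Z$. There is a function $\pi(Q,h,j)\in[0,1]$ of the noise over $Q^\circ$, with
\[
\E\,\pi(Q,h,j)\le C_m(r_s/h)^p,
\]
such that the following holds. Given the disorder and the values of $u$ off $Q^\circ$, the probability that $Q$ is an $(m,h)$-defect and $\lfloor u(x_Q)/h\rfloor=j$ is at most $\pi(Q,h,j)$.
\end{lem}
\begin{proof}
Partition $Q$ into at most $(m+1)^d$ blocks of diameter at most $s/m$. On the event in question, $u$ is within $h$ of a function $g$ that is constant on blocks, takes values in $h\Z$, and satisfies $|g-jh|\le(m+2)h$. There are at most $C_m$ such functions. By the maximum principle $|\hat u-\hat g|\le h$, and so $\max_Q|u-\hat g|>2h$.

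Fix $g$, and suppose that $|u-g|\le h$ on $\partial Q$. By Lemma \ref{lem:order}(a), the conditional probability that $\max_Q(u-\hat g)>2h$ is at most the probability of the same event under the boundary values $g+h$. By Lemma \ref{lem:shear}(a), the latter has expectation at most $(r_s/h)^p$. Deviations below $\hat g$ are treated with $g-h$. Sum over $g$ and the two signs, and truncate at $1$.
\end{proof}

Given a reference cube $Q_0$ of side $s_0$, define for a cube $Q$ of side $s$
\[
\fd(Q)=\frac{(s+s_0+\dist(Q,Q_0))^2}{ss_0},\qquad w(Q)=\Big(\frac s{s_0}\Big)^{\zeta}\fd(Q)^{1/20}.
\]
If $Q'\subseteq Q$ have sides $s'\le s$, then $\fd(Q)\le(s/s')\,\fd(Q')$ and $\fd(Q')\le4(s/s')\,\fd(Q)$. As $\zeta+1/20<1/2$, this gives
\begin{equation}\label{eq:weights}
w(Q)\le(s/s')^{1/2}\,w(Q'),\qquad w(Q')\le2(s'/s)^{\alpha}\,w(Q).
\end{equation}

\begin{lem}\label{lem:deterministic}
There is $m_0=m_0(d)$ with the following property. Let $u\ne0$ be any configuration, let $Q_0\subseteq\Om_L$ be a cube, and let $\Psi=\max_{Q'\subseteq\Om_L}\osc_{Q'}u/w(Q')$. Then some $Q\in\bigcup_s\cQ_s$ is an $(m_0,h)$-defect, for some $h\in2^{\Z}$ with $h\ge c\,\Psi\,w(Q)$.
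\end{lem}
\begin{proof}
Let $Q'$ attain the maximum, let $s'$ be its side, and let $D=\osc_{Q'}u$. Let $n\ge4$ be a large constant, and let $s$ be the power of two in $[ns',2ns')$. If $s\ge L$, take $Q=\Om_L$. Otherwise take $Q\in\cQ_s$ containing $Q'$ such that each face of $Q$ either lies in $\partial\Om_L$ or is at distance at least $s/4$ from $Q'$. Such a cube is obtained by roughly centering a cube on $Q'$ and sliding it into $\Om_L$. In both cases, \eqref{eq:weights} gives
\[
\osc_Qu\le\Psi w(Q)\le\sqrt{2n}\,D .
\]

We claim that $\osc_{Q'}\hat u\le D/2$. If $Q=\Om_L$, then $\hat u=0$. Otherwise, extend $\hat u$ by odd reflection across the faces that lie in $\partial\Om_L$. The extension is harmonic within distance $s/4$ of $Q'$, and its oscillation is at most $2\osc_Qu$. The gradient estimate for discrete harmonic functions gives $\osc_{Q'}\hat u\le Cn^{-1}\sqrt{2n}\,D$. We fix $n$ so that this is at most $D/2$.

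It follows that $\ex_Qu\ge D/4$. Take $h\in2^\Z$ with $D/32<h\le D/16$, so that $\ex_Qu>3h$ and $h\ge c\Psi w(Q)$. If the side of $Q''\subseteq Q$ is at most $1/m$ times that of $Q$, then \eqref{eq:weights} gives $\osc_{Q''}u\le2m^{-\alpha}\sqrt{2n}\,D$. So $Q$ is an $(m,h)$-defect once $m$ is a large constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:holder}]
Take $Q_0=\Om_L$. Then $w(Q)$ is within a factor $2$ of $(s/L)^\alpha$, so $\Psi\ge\Phi/2$. If $\Phi>tr_L$, there is an $(m_0,h)$-defect $Q\in\cQ_s$ with
\[
h\ge c\,\Phi\,(s/L)^\alpha\ge c\,t\,r_s(L/s)^{1/20}.
\]
Its index $j=\lfloor u(x_Q)/h\rfloor$ satisfies $|j|\le\Phi/h+1\le CL/s$. Summing Lemma \ref{lem:defect} over $s$, $Q$, $j$ and $h$ gives
\[
\P(\Phi>tr_L)\le Ct^{-p}\sum_{s\le L}(L/s)^{d+1-p/20}\le Ct^{-p}.\qedhere
\]
\end{proof}

\subsection{The Environment Seen from the Interface}

The union bound over $j$ above loses a power of $L/s$. We now remove this loss for a typical cube. Define the finite quantity
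\[
\kappa=1+\max_{s\le L}\ \avg_{Q\in\cQ_s}\frac{\E\langle\osc_Qu\rangle}{r_s}.
\]
The next lemma says that the interface cannot select rare local environments too often.

\begin{lem}\label{lem:selection}
Let $s\le L$ and $h\ge r_s$. For $Q\in\cQ_s$ and $j\in\Z$, let $\pi(Q,j)\in[0,1]$ be a function of the noise over $Q^\circ$ with $\E\pi(Q,j)\le\pi_0$. Then, with $j_Q=\lfloor u(x_Q)/h\rfloor$,
\[
\avg_{Q\in\cQ_s}\E\langle\pi(Q,j_Q)\rangle\le C\kappa\,\pi_0^{1/3}.
\]
\end{lem}
\begin{proof}
We may assume $0<\pi_0\le1$. Let $n$ be the power of two in $[\pi_0^{-1/3},2\pi_0^{-1/3})$, and let $\ell=\min(L,ns)$. Tile $\Om_L$ by cubes $P$ of side $\ell$, and let $k=(k_P)$ with $k_P=\lfloor u(x_P)/r_\ell\rfloor$.

We first bound the Shannon entropy $H$ of $k$. The coordinate with $x_P=0$ vanishes, so $H=0$ if $\ell=L$. Every other corner $x_P$ belongs to a preceding tile $P'$, and $|k_P-k_{P'}|\le1+\osc_{P'}u/r_\ell$. An integer random variable $X$ has entropy at most $C(1+\E|X|)$. Hence $H\le C\kappa(L/\ell)^d$, and in either case $H\le C\kappa n^{-d}|\cQ_s|$.

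Assign each $Q\in\cQ_s$ to a tile $P\ni x_Q$. By Markov's inequality, the expected fraction of cubes $Q$ whose tile has $\osc_Pu>nr_\ell$ is at most $C\kappa/n$. For any other $Q$, the index $j_Q$ lies in a set of at most $Cn^2$ integers determined by $k$. Let $\pi^*(Q,k)$ be the maximum of $\pi(Q,j)$ over this set.

Split $\cQ_s$ into at most $4^d$ classes of cubes with disjoint interiors, and let $\Sigma(k)$ be the sum of $\pi^*(Q,k)$ over one class. For deterministic $k_0$ the summands are independent, lie in $[0,1]$, and have mean at most $Cn^2\pi_0$. So $\E e^{\Sigma(k_0)}\le e^{M}$ with $M=Cn^2\pi_0|\cQ_s|$. Let $\mathsf p$ be the probability mass function of $k$. Then
\[
\E\big\langle e^{\Sigma(k)}\mathsf p(k)\big\rangle\le\sum_{k_0}\mathsf p(k_0)\,\E e^{\Sigma(k_0)}\le e^M,
\]
and Jensen's inequality gives $\E\langle\Sigma(k)\rangle\le M+H$. The average in the statement is therefore at most $C(\kappa n^{-1}+n^2\pi_0)$.
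\end{proof}

\begin{prop}\label{prop:osc}
We have $\kappa\le C$.
\end{prop}
\begin{proof}
For $Q\in\cQ_s$ and $t\ge1$, let $q(Q,t)$ be the probability that $Q$ is an $(m_0,h)$-defect for some $h\in2^\Z$ with $h\ge tr_s$. Lemmas \ref{lem:defect} and \ref{lem:selection}, summed over $h$, give
\[
\avg_{Q\in\cQ_s}q(Q,t)\le C\kappa\,t^{-p/3}.
\]
Let $Q_0\in\cQ_{s_0}$ and let $t$ be large. If $\osc_{Q_0}u>tr_{s_0}$, then $\Psi\ge tr_{s_0}/2$. By Lemma \ref{lem:deterministic} there is a defect $Q\in\cQ_s$, for some $s$, with $h\ge c\,t\,r_s\,\fd(Q)^{1/20}$.

Group the pairs $(Q_0,Q)$ according to the integer $i\ge0$ with $2^i\le\fd(Q)<2^{i+1}$. For a given $i$, the ratios $s/s_0$ and $s_0/s$ are at most $2^{i+1}$, so there are at most $2i+3$ values of $s$. For a given $Q$ there are at most $C(2^is/s_0)^{d/2}$ choices of $Q_0$. Also $|\cQ_s|/|\cQ_{s_0}|\le C(s_0/s)^d$. Therefore
\[
\avg_{Q_0\in\cQ_{s_0}}\P(\osc_{Q_0}u>tr_{s_0})\le C\kappa\sum_{i\ge0}(i+1)\,2^{id}\,\big(t\,2^{i/20}\big)^{-p/3}\le C\kappa\,t^{-2},
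\]
where we used $p/60>3$. Integrating $\min(1,C\kappa t^{-2})$ over $t$ gives $\kappa\le C\sqrt\kappa$.
\end{proof}

\subsection{Records Are Active}

The danger here is that $\rho(L)$ might be determined by very rare events. We exclude this by showing that a large H\"older continuous interface needs two independent defects. This is the only place where we use $d\ge2$.

\begin{proof}[Proof of Proposition \ref{prop:record}]
Write $r=r_L=\rho(L)$ and $E=E_L$. Choose $h$ with $\P(\|u\|_\infty>h)\ge\frac12(r/h)^p$. Necessarily $h\ge r/2$. By Proposition \ref{prop:holder} there is a constant $\Gamma$ such that the event
\[
\mathcal E=\{\|u\|_\infty>h,\ \Phi\le\Gamma h\}
\]
has probability at least $\frac14(r/h)^p$.

Call a closed cube $\mathsf q\subseteq[0,1]^d$ standard if it has side $2^{-k}$ and corners in $2^{-k-2}\Z^d$ for some $k$. For each standard $\mathsf q$, choose a countable family that is $C^2$-dense among the smooth functions compactly supported in its interior. Enumerate all the resulting pairs as $(\mathsf q_i,\chi_i)_{i\ge1}$, and write $\chi_i^L(x)=\chi_i(x/L)$.

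We claim that there is $k=k(d)$ such that, if $L\ge k$ and $u\in\mathcal E$, there are $i,i'\le k$ with $\mathsf q_i\cap\mathsf q_{i'}=\emptyset$ and
\begin{equation}\label{eq:two}
\min\big(|(u,\Delta\chi_i^L)|,\,|(u,\Delta\chi_{i'}^L)|\big)\ge k^{-1}hL^{d-2}.
\end{equation}
If not, take a counterexample for each $k$ and rescale it to the function $u(L\,\cdot)/h$. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly to a continuous $f\ne0$ on $[0,1]^d$ that vanishes on the boundary. Of any two disjoint standard cubes, $f$ is weakly harmonic in the interior of at least one. So $f$ is harmonic in $(0,1)^d$ outside at most one point. As $f$ is bounded and $d\ge2$, this singularity is removable. Hence $f=0$, a contradiction.

Let $L$ be large, and let $Q=L\mathsf q_i\cap\Z^d$ with $i$ as in \eqref{eq:two}. The harmonic extension $\hat u$ in $Q$ is orthogonal to $\Delta\chi_i^L$, so $\ex_Qu\ge ch$. Since $\Phi\le\Gamma h$, the cube $Q$ is an $(m,c'h)$-defect, with an index $|j|\le C$, for suitable constants $m$ and $c'$. The same holds for $i'$. Apply Lemma \ref{lem:defect} to the two disjoint cubes in turn. The two functions $\pi$ are independent, so
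\[
\tfrac14(r/h)^p\le\P(\mathcal E)\le C(r/h)^{2p}.
\]
Thus $h\le Cr$ and $\P(\mathcal E)\ge c$.

It follows that for some $\chi\in\{\pm\chi_1,\dots,\pm\chi_k\}$, the set $\cU=\{u:(u,\Delta\chi^L)\ge crL^{d-2}\}$ has probability at least $c$. Let $\varphi=\lambda r\chi^L$ for a small constant $\lambda>0$. With probability at least $c/2$ we have $\langle\one_\cU\rangle^{W^\varphi}\ge c/2$, and then Lemma \ref{lem:shear}(b) gives
\[
F_L^W-F_L^{W^\varphi}\ge(c\lambda-C\lambda^2)E-C\beta^{-1}\ge c'E,
\]
provided $\eps$ is small. The function $\varphi$ is supported in $J_\eta$ for a constant $\eta>0$. So $W$ and $W^\varphi$ agree off $J_\eta$ and have the same conditional law given the noise there. Hence $4\sigma_\eta(L)^2\ge\E(F_L^W-F_L^{W^\varphi})^2\ge cE^2$.
\end{proof}

\section{Planting a Favorable Patch}\label{section:planting}

In this section and the next, constants may also depend on $\eta$. Let $2s\le L$ be scales, let $K$ be a large parameter, and set $A=K^{1/8}$. Tile $[L/4,3L/4]^d$ by $(L/2s)^d$ cubes of side $s$. A \emph{cell} of scale $s$ is a region
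\[
\fc=Q^\circ\times[a-2Ar_s,\,a+2Ar_s]\times\cZ,
\]
where $Q$ is one of these tiles, $a\in5Ar_s\Z$ and $|a|\le3r_L+\sqrt K\,r_s$. Distinct cells of the same scale are disjoint.

\begin{prop}\label{prop:planting}
For each $\eta$ there is $K_0$ such that, for all $K\ge K_0$ and all $n$, the following holds with some $\eps>0$. Suppose that $2s\le L\le ns$, and that $s$ is $\eta$-active and $\eps$-large at a level $\theta\ge\Theta(L)$. Then for each cell $\fc$ of scale $s$ there is a centered function $Y_\fc$ of the noise in $\fc$, with $0\le1+Y_\fc\le e^{CK^2}$, such that
\[
\sum_\fc\E[F_LY_\fc]\ge c\,K^{3/2}A^{-1}(L/s)^dE_s .
\]
The constants $c,C$ do not depend on $K$ or $n$.
\end{prop}

\begin{proof}
Write $r=r_s$ and $E=E_s$. Here $o(1)$ denotes a quantity that tends to zero as $K\to\infty$ and $\eps\to0$, uniformly in all other parameters except $\eta$.

\medskip\noindent\emph{Step 1: construction of the patch.}
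Fix a tile $Q$ with core $J=J_\eta(Q)$, and a height $a\in5Ar\Z$. Let $\fc$ be the corresponding region. Let $\cN$ be the part of $\fc$ over $J$, and call the noise in $\fc\setminus\cN$ the \emph{buffer}. Let $F^a$ be the free energy in $Q$ with boundary value $a$. Let $\cV=\{v:\|v-a\|_\infty\le Ar\}$, and set
\[
G=\E\big[F^a(\cV)\,\big|\,\text{the noise in }\fc\big].
\]
By Lemma \ref{lem:concentration} and largeness,
\begin{equation}\label{eq:Gclose}
\|G-F^a(\cV)\|_2\le s^{d/2}\omega(Ar)\le\eps E .
\end{equation}
Also $0\le F^a-F^a(\cV)\le\beta^{-1}\log2$ outside an event of probability $2A^{-p}$. Hence
\begin{equation}\label{eq:FG}
\P(|F^a-G|>\eta E/4)=o(1).
\end{equation}
Let $G'$ be obtained from $G$ by resampling the noise in $\cN$. By \eqref{eq:PZ} and \eqref{eq:FG}, there is $c_0=c_0(\eta)>0$ with $\P(|G-G'|\ge\eta E/2)\ge c_0$.

Given the buffer, $G$ is a convex and increasing function of the noise in $\cN$. By Lemma \ref{lem:classical}, its conditional law is that of $q(\mathsf g)$, where $\mathsf g$ is a standard Gaussian and $q$ is a convex non-decreasing function depending on the buffer. Choose $t_0$ with $2\P(|\mathsf g|>t_0)=c_0/2$. Call the buffer \emph{good} if $q(t_0)-q(-t_0)\ge\eta E/2$. If the buffer is not good, the conditional probability that $|G-G'|\ge\eta E/2$ is at most $c_0/2$. So the buffer is good with probability at least $c_0/2$.

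Let $\tau=q(t_0+4t_0K/\eta)$. For a good buffer, convexity gives $\tau\ge q(t_0)+KE$. In all cases $\P(G\ge\tau\mid\text{buffer})\ge e^{-CK^2}$. We define
\[
Y_\fc=\one\{\text{good}\}\Big(\frac{\one\{G\ge\tau\}}{\P(G\ge\tau\mid\text{buffer})}-1\Big).
\]
It is centered and satisfies $0\le1+Y_\fc\le e^{CK^2}$.

\medskip\noindent\emph{Step 2: the gain from one patch.}
Let $\cU_a$ and $\cV^+$ be the sets of Lemma \ref{lem:order}(b) with $a'=a+3Ar$. Put $X=F_L(\cU_a)-F^a(\cV^+)$, so that
\[
F_L\ge X+F^a(\cV).
\]
Let $\E_\cN$ denote integration over the noise in $\cN$ only, and let $\bar X=\E_\cN X$. Over $J$, the configurations in $\cU_a$ and $\cV^+$ stay at distance at least $Ar$ from $\cN$. So Lemma \ref{lem:concentration} gives $\|X-\bar X\|_2\le2\eps E$. With \eqref{eq:Gclose}, we get $F_L\ge\bar X+G-\mathsf e$ for a variable $\mathsf e\ge0$ with $\|\mathsf e\|_2\le3\eps E$. In particular,
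\[
F_L\ge\max(F_L,\bar X+\tau)-\mathsf e\qquad\text{on }\{G\ge\tau\}.
\]
Since $b\ge0$, both $\max(F_L,\bar X+\tau)$ and $\one\{G\ge\tau\}$ are increasing functions of the noise in $\cN$. By the Harris inequality,
\[
\E_\cN\big[\max(F_L,\bar X+\tau)(1+Y_\fc)\big]\ge\E_\cN\max(F_L,\bar X+\tau).
\]
Subtract $\E_\cN F_L$, integrate over the noise for which the buffer is good, and replace $\bar X$ by $X$. This gives
\begin{equation}\label{eq:gain}
\E[F_LY_\fc]\ge\E\big[\one\{\text{good}\}\,(X+\tau-F_L)_+\big]-5\eps e^{CK^2}E .
\end{equation}

Call the height $a$ \emph{usable} if the buffer is good, $G\le q(t_0)$ and $F^a\le G+E$. In that case $\tau\ge F^a+(K-1)E$. As $F^a(\cV^+)\le F^a$, we then have
\begin{equation}\label{eq:usable}
X+\tau-F_L\ge F_L(\cU_a)-F_L+(K-1)E .
\end{equation}
Usability depends only on the noise over $Q^\circ$. Its first two conditions hold with probability at least $c_0/4$, independently for different $a\in5Ar\Z$. The third fails with probability $o(1)$.

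\medskip\noindent\emph{Step 3: steering the interface to the patch.}
Let $D=c_1\sqrt K\,r$, where $c_1\le1$ is a small constant, and let $\varphi=D\psi_Q$. For $j\in\Z$ define
\begin{align*}
\mathcal S_j&=\{u:\ \lfloor u(x_Q)/r\rfloor=j,\ \osc_Qu\le Ar\},\\
I_j&=5Ar\Z\cap[jr+D/4,\ jr+3D/4].
\end{align*}
For large $K$ we have $D\ge16Ar$. Since $\varphi=0$ on $\partial Q$ and $\varphi=D$ on $J$, it follows that
\begin{equation}\label{eq:inclusion}
\mathcal S_j+\varphi\subseteq\cU_a\qquad\text{for all }a\in I_j .
\end{equation}
Moreover $|I_j|\ge c\sqrt K/A$, which tends to infinity with $K$. Call $j$ \emph{rich} if at least $c_0|I_j|/16$ of the heights in $I_j$ are usable. By the last paragraph of Step 2 and the inequalities of Chebyshev and Markov, a fixed $j$ fails to be rich with probability $o(1)$.

Let $\mathcal J=\{j:|j|\le2r_L/r+1\}$. Let $\mathcal A_Q$ be the event that
\begin{enumerate}
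\item[(i)] $\langle\one\{\osc_Qu\le Ar\}\rangle^W\ge1/2$, and
\item[(ii)] some rich $j\in\mathcal J$ has $\langle\one_{\mathcal S_j}\rangle^{W^\varphi}\ge1/(10|\mathcal J|)$.
\end{enumerate}
We claim that the average of $\P(\mathcal A_Q)$ over the tiles is at least $1/2$. The tiles form a fixed fraction of $\cQ_s$. So by Proposition \ref{prop:osc}, (i) fails with average probability at most $C/A$.

For (ii), sample $\tilde u$ from the Gibbs measure in $W^\varphi$ and let $j=\lfloor\tilde u(x_Q)/r\rfloor$. For each $Q$, the pair $(W^\varphi,\tilde u)$ has the law of $(W,u)$. Then $j\notin\mathcal J$ with probability at most $2^{-p}$, and $\tilde u\notin\mathcal S_j$ with average probability at most $C/A$. The richness of a fixed index is a function of $W^\varphi$ over $Q^\circ$. Hence Lemma \ref{lem:selection} with $h=r$, together with Proposition \ref{prop:osc}, shows that $j$ is not rich with average probability $o(1)$. Finally, the probability that $\tilde u$ belongs to a set $\mathcal S_{j'}$, $j'\in\mathcal J$, of Gibbs mass less than $1/(10|\mathcal J|)$ is at most $1/10$. This proves the claim.

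Suppose that $\mathcal A_Q$ holds, and let $j$ be as in (ii). We apply Lemma \ref{lem:shear}(b) twice, using \eqref{eq:cutoff} and $Ar\le D$. With the shear $-\varphi$ and (i), we get
\[
F_L^{W^\varphi}\ge F_L^W-\beta^{-1}\log2-CD^2s^{d-2}.
\]
With the shear $\varphi$, (ii) and \eqref{eq:inclusion}, we get for all $a\in I_j$
\[
F_L^W(\cU_a)\ge F_L^{W^\varphi}-\beta^{-1}\log(10|\mathcal J|)-CD^2s^{d-2}.
\]
Here $D^2s^{d-2}=c_1^2KE$, and $|\mathcal J|$ is bounded in terms of $n$. So if $c_1$ is a small constant and $\eps$ is small in terms of $n$, then $F_L(\cU_a)\ge F_L-KE/2$. By \eqref{eq:usable}, on $\mathcal A_Q$ there are at least $c\sqrt K/A$ heights $a$ with a good buffer and
\[
X+\tau-F_L\ge KE/4 .
\]
All of them satisfy $|a|\le3r_L+\sqrt K\,r$, so they correspond to cells.

It remains to sum \eqref{eq:gain} over all cells. The main terms contribute at least $cK^{3/2}A^{-1}(L/s)^dE$. The number of cells is bounded in terms of $K$ and $n$, so the error terms are absorbed when $\eps$ is small.
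\end{proof}

\section{Proofs of Propositions \ref{prop:onestep} and \ref{prop:multiscale}}\label{section:multiscale}

Both proofs test the free energy against sums of the variables $Y_\fc$, through \eqref{eq:test}. We will use the following consequence of \eqref{eq:flory}:
\begin{equation}\label{eq:invariance}
(L/s)^{d/2}\,(r_s/r_L)^{1/2}\,E_s=E_L .
\end{equation}

\subsection{One Scale}

\begin{proof}[Proof of Proposition \ref{prop:onestep}]
Apply Proposition \ref{prop:planting} with $K=K_0$, and let $S=\sum_\fc Y_\fc$. This is a sum of at most $C(L/s)^dr_L/r_s$ independent, centered, bounded terms. So $\|S\|_2^2\le C(L/s)^dr_L/r_s$, while $\E[F_LS]\ge c(L/s)^dE_s$. By \eqref{eq:test} and \eqref{eq:invariance}, $\sigma_{1/4}(L)\ge cE_L$. The constant does not depend on $n$, so we may take $\eta'=\min(c,1/4)$.
\end{proof}

\subsection{Many Scales}

\begin{proof}[Proof of Proposition \ref{prop:multiscale}]
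We choose the parameters in the following order. First, $K\ge K_0$ is a large constant, fixed at the end in terms of $\eta$. Let $q=CK^2\ge4$ be such that $1+Y_\fc\le e^q$ in Proposition \ref{prop:planting}, and let $k=\lceil e^{2q}\rceil$. Next, $M$ is a power of two that is large in terms of $K$, with $M^\zeta\ge\sqrt K$. Put $n=M^k$, and finally take $\eps\le1$ from Proposition \ref{prop:planting}.

Let $L=ns$, and suppose for a contradiction that $\Theta(L)\le\theta$. For $1\le i\le k$ let $s_i=M^{i-1}s$, and define
\[
N_i=\Big(\frac L{s_i}\Big)^d\frac{r_L}{A\,r_{s_i}},\qquad S_i=N_i^{-1/2}\sum_{\fc\text{ of scale }s_i}Y_\fc,\qquad T_i=S_1+\dots+S_i .
\]
As $\sqrt K\,r_{s_i}\le r_L$, there are at most $CN_i$ cells of scale $s_i$. Hence $\|S_i\|_2\le Ce^q$. By Proposition \ref{prop:planting} and \eqref{eq:invariance}, $\E[F_LS_i]\ge cK^{3/2}A^{-1/2}E_L$. Therefore
\begin{equation}\label{eq:signal}
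\E[F_LT_k]\ge c\,k\,K^{3/2}A^{-1/2}E_L .
\end{equation}

To bound $\|T_k\|_2$, we claim that for $i<k$,
\begin{equation}\label{eq:cross}
\E[T_iS_{i+1}]\le CK\|T_i\|_2+1 .
\end{equation}
Fix a cell $\fc$ of scale $s_{i+1}$, lying over a tile $Q$. Let $T_\fc$ be the conditional expectation of $T_i$ given the noise in $\fc$. The variable $1+Y_\fc$ is a probability density bounded by $e^q$, so its norm in $L^{q/(q-1)}$ is at most $e$. As $T_\fc$ is centered, H\"older's inequality gives
\[
\E[T_iY_\fc]=\E[T_\fc(1+Y_\fc)]\le e\,\|T_\fc\|_q .
\]

Write $T_\fc=\sum_PT_{\fc,P}$, where $P$ runs over the $M^d$ tiles of side $s_i$ in $Q$, and $T_{\fc,P}$ collects the cells of scales $s_1,\dots,s_i$ that lie over $P$. These variables are independent and centered. For $l\le i$, the number of cells of scale $s_l$ over $P$ that meet $\fc$ is at most
\[
C\Big(\frac{s_i}{s_l}\Big)^d\frac{r_{s_{i+1}}}{r_{s_l}}=CM^{-d}\frac{N_l}{N_{i+1}}.
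\]
Their contributions to $T_{\fc,P}$ are independent, centered and bounded by $e^qN_l^{-1/2}$. The other cells of that scale contribute zero. Hoeffding's inequality and a sum over $l$ give
\[
\|T_{\fc,P}\|_q\le C_KM^{-d/2}N_{i+1}^{-1/2}.
\]
By Rosenthal's inequality (Lemma \ref{lem:classical}) and $q\ge4$,
\[
\|T_\fc\|_q\le C\sqrt q\,\|T_\fc\|_2+C_KM^{-d/4}N_{i+1}^{-1/2}.
\]
The variables $T_\fc$, for the different cells of scale $s_{i+1}$, are the projections of $T_i$ onto mutually orthogonal subspaces. So $\sum_\fc\|T_\fc\|_2^2\le\|T_i\|_2^2$. Summing over these at most $CN_{i+1}$ cells, and using the Cauchy--Schwarz inequality, we obtain
\[
\E[T_iS_{i+1}]\le C\sqrt q\,\|T_i\|_2+C_KM^{-d/4}.
\]
This is \eqref{eq:cross} when $M$ is large.

From \eqref{eq:cross} we get $\|T_{i+1}\|_2^2\le(\|T_i\|_2+CK)^2+Ce^{2q}$. By induction, and the choice of $k$,
\[
\|T_k\|_2\le CKk+Ce^q\sqrt k\le CKk .
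\]
Combining this with \eqref{eq:signal} and \eqref{eq:test} gives
\[
\sigma_{1/4}(L)\ge cK^{1/2}A^{-1/2}E_L=cK^{7/16}E_L .
\]
On the other hand, $L$ is $\eps$-large, so Lemma \ref{lem:variance}(b) gives $\sigma_{1/4}(L)\le CE_L$. Neither constant depends on $K$. This is a contradiction when $K$ is large enough.
\end{proof}

This completes the proofs of all the statements used in Section \ref{section:main}, and so of Theorems \ref{thm:main} and \ref{thm:precise}.

\begin{appendices}

\section{Concentration and Correlation Inequalities}\label{section:appendix}

This appendix states the classical inequalities used above in the form in which we need them.

\begin{lem}\label{lem:concentration}
Let $\cU$ be a set of configurations with finite free energy, and let $\cN$ be a region of the noise lying over at most $v$ sites. Suppose that $|u_x-y|\ge h$ for all $u\in\cU$ and $(x,y,z)\in\cN$. Then $Z=F(\cU)-\E_\cN F(\cU)$ satisfies
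\[
\|Z\|_2\le\sqrt v\,\omega(h),\qquad\P\big(|Z|>t\sqrt v\,\omega(h)\big)\le2e^{-t^2/2}.
\]
\end{lem}
\begin{proof}
Shift the noise by a function $f\in L^2$ supported in $\cN$. By the Cauchy--Schwarz inequality, the energy of each $u\in\cU$ changes by at most $\sqrt v\,\omega(h)\|f\|_2$, and hence so does $F(\cU)$. Now apply the Gaussian Poincar\'e and concentration inequalities, conditionally on the noise off $\cN$.
\end{proof}

A function of a white noise is called increasing if it does not decrease under shifts by non-negative functions in $L^2$. It is called convex if it is convex along shifts in $L^2$. Every restricted free energy has both properties, and they are preserved by integrating out part of the noise.

\begin{lem}\label{lem:classical}
\begin{enumerate}
\item \emph{(Four functions theorem \cite{AD,KR}.)} If non-negative measurable functions on $\R^n$ satisfy $f_1(x)f_2(y)\le f_3(x\wedge y)f_4(x\vee y)$ for all $x,y$, then $\int f_1\int f_2\le\int f_3\int f_4$.
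\item \emph{(Harris \cite{Harris}.)} Two square integrable increasing functions of a white noise have non-negative covariance.
\item \emph{(Ehrhard \cite{Ehrhard}.)} A square integrable convex function of a white noise has the law of $q(\mathsf g)$, where $\mathsf g$ is a standard Gaussian and $q$ is convex and non-decreasing.
\item \emph{(Rosenthal's inequality, with the constants of \cite[Theorem 4.1]{Pinelis}.)} For independent centered variables $X_i$ and $q\ge2$, with a universal constant $C$,
\[
\Big\|\sum_iX_i\Big\|_q\le C\sqrt q\,\Big\|\sum_iX_i\Big\|_2+Cq\Big(\sum_i\|X_i\|_q^q\Big)^{1/q}.
\]
\end{enumerate}
\end{lem}

The second and third statements are usually given for finitely many independent Gaussians. In that setting the third is equivalent to the concavity of the inverse Gaussian distribution function composed with the distribution function of the variable. To pass to white noise, condition on the values of the noise on finitely many disjoint sets. This preserves monotonicity and convexity, and the conditional expectations converge in $L^2$ as the sets are refined.

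\end{appendices}

\end{document}
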